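# Limits of weighted $\ell_1$-minimization for arbitrary measurement matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The recovery thresholds of $\ell_1$-minimization are known precisely for Gaussian matrices, but the best threshold over all matrices has been known only up to constant factors. We prove that no $(n-r)\times n$ matrix, with any choice of weights, recovers all vectors with more than $(\rho_*+r^{-1/2})n$ non-zero entries, where $\rho_*=0.2390\ldots$. This matches Schneider's 1975 construction. It determines asymptotically how neighborly a centrally symmetric $(n-r)$-polytope with $2n$ vertices can be when $r\to\infty$ and $r=o(n)$. We then show that the best rate at which linear programming corrects a fraction $\rho<\rho_*$ of arbitrary errors is of order $(\rho_*-\rho)^2$. The same method shows that a $(1+\varepsilon)$-Euclidean subspace of $\ell_p^n$, for $1\le p<2$ and $\varepsilon\ge n^{-1/6}$, has dimension $O(\varepsilon^2n)$. Thus Gordon's dependence on $\varepsilon$ in Dvoretzky's theorem for these spaces is optimal among all subspaces.

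## I. Introduction

Compressed sensing recovers a sparse vector $x\in\mathbb R^n$ from measurements $y=Ax$, where $A$ has $m<n$ rows. The standard decoder returns the solution of least $\ell_1$ norm [1], [2]. Its performance is well understood when $A$ is Gaussian. Much less is known about what it can achieve when $A$ is designed freely.

The question has two other readings. Put $r=n-m$. The kernel of $A$ is a real linear code of rate $r/n$, and recovery of all $k$-sparse vectors means that linear programming corrects $k$ arbitrary errors [1]. It also means that the columns of $A$ and their negatives are the vertices of a $k$-neighborly centrally symmetric polytope: any $k$ vertices that include no antipodal pair span a face [3].

The geometric version is the oldest. McMullen and Shephard [4] found the largest possible $k$ for $r=1,2$, and showed that $k\le(m+1)/3$ whenever $r\ge2$. Schneider [5] showed that $k\ge(0.2390-o(1))n$ is possible for every fixed $r$. Linial and Novik [6] determined the largest $k$ up to constant factors, and finding its value is Problem 3.4 in Novik's survey [7]. Dwork, McSherry and Talwar [8] proved that $0.2390\ldots$ is the exact threshold for Gaussian codes of low rate, but their converse is specific to that ensemble. For arbitrary matrices with $r\to\infty$ and $r=o(n)$, we know of no result that narrows the interval $[0.2390,\,1/3]$.

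There is a similar gap for Euclidean sections of the cross-polytope. Improving on Figiel, Lindenstrauss and Milman [9], Gordon [10] proved that $\ell_p^n$, $1\le p<2$, contains $(1+\varepsilon)$-Euclidean subspaces of dimension $\lfloor c\varepsilon^2n\rfloor$. The factor $\varepsilon^2$ is known to be needed for random subspaces [11], and in an example of Figiel whose norm depends on $\varepsilon$ (see [12]). For arbitrary $r$-dimensional Euclidean subspaces of $\ell_1^n$, Bourgain, Lindenstrauss and Milman [13] proved $n\ge c(r)\varepsilon^{-2(r-1)/(r+2)}$, which is informative for fixed $r$. Bounds with logarithmic losses for worst-case subspaces of $L_p$ appear in [14]. To our knowledge, the bound $n\ge cr/\varepsilon^2$ for all Euclidean subspaces has been open.

We close both gaps. Our scalar analysis resembles a calculation of Misra and Parrilo [15], who build on [16]. They test the weighted cross-polytope against a Gaussian vector and threshold each coordinate in proportion to its weight. The expectation splits into scalar shrinkage terms, one for each weight, and optimizing these terms separately identifies the best weights. They use this to design a decoder for Gaussian matrices. We use similar scalar terms to prove a converse for all matrices. By a theorem of Forster [17], every kernel can be viewed as a weighted tight frame. Optimizing the resulting scalar terms gives the constant $0.2390\ldots$. Moreover, a matrix that comes close to this constant must have nearly constant weights, and this must remain true when the covariance of the test vector is changed.

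The dependence on the rate needs a further step. We reveal one part of the test vector and choose the covariance of the other part according to a Hessian, in the spirit of Subag's optimization of spin glasses [18]. The gain is the nuclear norm of that Hessian, and our main technical result is a sharp lower bound for it. The proof uses the little Grothendieck inequality of Pisier and Haagerup [19], [20], a Welch-type bound [21], and contraction estimates familiar from the fourth moment theorem [22].

Section II fixes notation and states the results. Section III develops the scalar analysis and the nuclear norm bound. Section IV proves the theorem on recovery, Section V treats Euclidean sections, and Section VI concludes.

## II. Problem Formulation

### A. Notation and parameters

We write $|\cdot|$ for the Euclidean norm. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ are the operator, Frobenius and nuclear norms, and $\langle X,Y\rangle=\operatorname{tr}X^TY$. The variable $Z$ is standard normal and $g$ is a standard Gaussian vector in $\mathbb R^r$. We put

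$$\gamma=\sqrt{r/n},\qquad t_0=\sqrt{2\log2},\qquad \rho_*=\mathbf P(|Z|>t_0)=0.2390\ldots$$

Let $\mathcal S$ be the set of real symmetric $r\times r$ matrices $S$ with $\operatorname{tr}S=0$ and $\|S\|\le1$. For symmetric $X$, taking $S$ to be half the traceless part of $\operatorname{sgn}X$ shows that

$$\max_{S\in\mathcal S}\langle X,S\rangle\ge\tfrac12\big(\|X\|_*-|\operatorname{tr}X|\big).\tag{1}$$

Positive constants $c,C$ may change from line to line. They, and the constants in $O(\cdot)$, are absolute unless stated otherwise.

### B. Weighted $\ell_1$-minimization

For positive weights $w_1,\dots,w_n$, the decoder is

$$\min\ \sum_iw_i|z_i|\qquad\text{subject to}\quad Az=Ax.$$

Every $k$-sparse $x$ is the unique solution if and only if

$$\sum_{i\in J}w_i|h_i|<\sum_{i\notin J}w_i|h_i|\qquad\text{for all }h\in\ker A\setminus\{0\}\text{ and }|J|\le k.\tag{2}$$

This is the null space property [23, Ch. 4], applied after rescaling the columns.

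For $1\le r<n$, let $K(n,r)$ be the largest $k$ for which some $(n-r)\times n$ matrix and some weights satisfy (2). Taking $J$ to index the largest terms shows that $K(n,r)<n/2$. By [3], for $n-r\ge2$ this number is the largest neighborliness of a centrally symmetric $(n-r)$-polytope with $2n$ vertices.

### C. Problem statement

We address two questions.

- How large is $K(n,r)$, and how does it fall as the rate $r/n$ grows?
- How large can a nearly Euclidean section of the cross-polytope be?

Our main result concerns the first.

**Theorem 1.** *(a) For all $1\le r<n$,*

$$\big\lfloor\rho_*n-\sqrt{rn}\big\rfloor\le K(n,r)\le\rho_*n+\frac n{\sqrt r}.$$

*In particular, $K(n,r)/n\to\rho_*$ whenever $r\to\infty$ and $r/n\to0$.*

*(b) There are absolute constants $c,r_0>0$ such that, for $r\ge\max(r_0,n^{2/3})$,*

$$K(n,r)\le\rho_*n-c\sqrt{rn}.$$

The upper bounds are the new statements. The lower bound is a quantitative form of the results of [5] and [8].

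Let $R(\rho)$ be the supremum of the limits of $r/n$ along sequences with $n\to\infty$ and $K(n,r)\ge\rho n$, and let $R(\rho)=0$ if there is no such sequence. This is the capacity of $\ell_1$ decoding against a fraction $\rho$ of arbitrary errors. Theorem 1 immediately gives the following.

**Corollary 1.** *If $\rho\ge\rho_*$, then $R(\rho)=0$. If $0<\rho<\rho_*$, then*

$$(\rho_*-\rho)^2\le R(\rho)\le C(\rho_*-\rho)^2.$$

The answer to the second question matches Gordon's construction.

**Theorem 2.** *For each $1\le p<2$ there is a constant $C_p$ with the following property. Let $n^{-1/6}\le\varepsilon\le1$, and suppose that a linear map $X:\mathbb R^r\to\mathbb R^n$ satisfies*

$$|\theta|\le\|X\theta\|_p\le(1+\varepsilon)|\theta|\qquad\text{for all }\theta\in\mathbb R^r.$$

*Then $r\le C_p\varepsilon^2n$.*

## III. Analysis of Weighted $\ell_1$-minimization

### A. Reduction to a weighted tight frame

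Forster's theorem [17] states the following. If $n\ge r$ and any $r$ of the vectors $a_1,\dots,a_n\in\mathbb R^r$ are linearly independent, then for some invertible $\Lambda$ the unit vectors $u_i=\Lambda a_i/|\Lambda a_i|$ satisfy

$$\frac1n\sum_iu_iu_i^T=\frac1rI.\tag{3}$$

**Lemma 1.** *Suppose $k=K(n,r)\ge1$. There are unit vectors $u_i$ satisfying (3) and weights $w_i>0$ such that, for every $\theta\in\mathbb R^r$, the vector $h_i=w_i\langle u_i,\theta\rangle$ obeys*

$$2\|h_J\|_1-\|h\|_1\le\Big(\frac{|J|}k-1\Big)_+\|h\|_1\qquad\text{for every }J\subset\{1,\dots,n\}.\tag{4}$$

*Proof.* Parametrize an $r$-dimensional subspace of the kernel in (2) and absorb the original weights. This gives $a_i\in\mathbb R^r$ such that

$$\sum_{i\in J}|\langle a_i,\theta\rangle|<\sum_{i\notin J}|\langle a_i,\theta\rangle|\qquad(|\theta|=1,\ |J|\le k).$$

By compactness these inequalities survive a small perturbation, so we may assume that Forster's theorem applies. Replace $\theta$ by $\Lambda^T\theta$ and put $w_i=|\Lambda a_i|$. This proves (4) for $|J|\le k$. For larger $J$, average over its $k$-element subsets. ∎

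The frame condition takes the place of independence between coordinates. The following lemma is proved in the Appendix.

**Lemma 2.** *Assume (3). Let $\theta$ be Gaussian, with any mean and with a non-singular covariance of condition number at most $\kappa$. If $Y_i$ is a square integrable function of $\langle u_i,\theta\rangle$, then*

$$\operatorname{Var}\Big(\frac1n\sum_iY_i\Big)\le\frac\kappa r\cdot\frac1n\sum_i\operatorname{Var}Y_i.$$

### B. The scalar cost of a weight

For every $h\in\mathbb R^n$, every $J$ and every $\tau>0$,

$$\sum_i\big||h_i|-\tau\big|\ge2\|h_J\|_1-\|h\|_1+\tau(n-2|J|),\tag{5}$$

with equality when $J=\{i:|h_i|>\tau\}$. This leads us to define

$$f(t)=\Big|\frac{|t|}{t_0}-1\Big|=1+\frac{2(|t|-t_0)_+-|t|}{t_0},\qquad\psi(s)=\mathbf Ef(sZ)\quad(s>0).$$

The function $\psi$ plays the role of the scalar term in [15], with the first power of the shrinkage function in place of its square. Differentiating gives

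$$\psi'(s)=\frac1{t_0}\mathbf E\big[|Z|\operatorname{sgn}(s|Z|-t_0)\big]=\frac1{t_0}\sqrt{\frac2\pi}\Big(2e^{-t_0^2/(2s^2)}-1\Big).$$

Thus $\psi''>0$ and $\psi'(1)=0$. The minimum value is

$$\psi_*=\psi(1)=\psi'(1)-\mathbf E\operatorname{sgn}(|Z|-t_0)=1-2\rho_*,$$

and

$$\psi(s)\ge\psi_*+c\min\{1,(s-1)^2\}.\tag{6}$$

**Lemma 3.** *In the setting of Lemma 1, suppose that $\rho=k/n\ge1/5$ and $r\ge180$. For every Gaussian $\theta$ as in Lemma 2 with $\kappa=3$, there is a number $\lambda>0$ such that*

$$\frac1n\sum_i\mathbf Ef\big(\lambda w_i\langle u_i,\theta\rangle\big)\le1-2\rho+\frac{27}{\sqrt r}.$$

*Proof.* By continuity, choose $\tau>0$ so that $J=\{i:|h_i|>\tau\}$ has expected size $k$. Lemma 2 gives $\operatorname{Var}(|J|/k)\le3/(\rho r)\le15/r$.

A Gaussian variable $Y$ satisfies $\mathbf E|Y|\ge|\mathbf EY|$ and $(\mathbf E|Y|)^2\ge\frac2\pi\operatorname{Var}Y$, so $\mathbf EY^2\le3(\mathbf E|Y|)^2$. By Minkowski's inequality, $(\mathbf E\|h\|_1^2)^{1/2}\le\sqrt3\,\mathbf E\|h\|_1$. Hence (4) and Cauchy–Schwarz give

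$$\mathbf E\big(2\|h_J\|_1-\|h\|_1\big)\le\delta\,\mathbf E\|h\|_1,\qquad\delta=\sqrt{45/r}\le\tfrac12.$$

Take $\lambda=t_0/\tau$, and let $V$ be the average to be bounded. Since $|h_i|/\tau\le1+f(\lambda h_i)$, the equality case of (5) gives $V\le1-2\rho+\delta(1+V)$. Therefore $V\le3$, and then $V\le1-2\rho+4\delta$. ∎

### C. Obtaining tighter bounds

The next theorem measures the gain from adapting the covariance of the test vector. For unit vectors $u_i$ and a symmetric matrix $S$, write

$$g_i=\langle u_i,g\rangle,\qquad q_i(S)=u_i^TSu_i.$$

**Theorem 3.** *Let $\varphi$ be a bounded even function with $\mathbf E\varphi(Z)=0$ and $\beta:=\mathbf E[\varphi(Z)(Z^2-1)]\ne0$. Let $4\le r\le n\le r^{3/2}$, let $u_1,\dots,u_n\in\mathbb R^r$ be unit vectors, and let $(\mu_i)$ be a probability vector. Assume that*

*(i) $B=\sum_i\mu_iu_iu_i^T$ satisfies $\|B-I/r\|_*\le1/8$;*

*(ii) $\sum_i\mu_iq_i(S)^2\le\gamma$ for every $S\in\mathcal S$.*

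*Then the matrix*

$$H(g)=\sum_i\mu_i\varphi(g_i)u_iu_i^T$$

*satisfies $\mathbf E\|H(g)\|_*\ge c_\varphi\gamma$, where $c_\varphi>0$ depends only on $\varphi$.*

We prove this in three steps. The first two pass to a subspace on which the fourth moment tensor is well spread, and the third constructs a test matrix.

For a subspace $L$ with orthogonal projection $P_L$, put

$$y_i=P_Lu_i,\qquad T=\sum_i\mu_iy_i^{\otimes4},\qquad e(L)=\|T\|_F^2=\sum_{i,j}\mu_i\mu_j\langle y_i,y_j\rangle^4.$$

If $\dim L\ge r/4$, then (i) gives $\sum_i\mu_i|y_i|^2=\langle B,P_L\rangle\ge1/8$. Keeping only the diagonal terms and using Cauchy–Schwarz twice, we obtain

$$e(L)\ge\sum_i\mu_i^2|y_i|^8\ge\frac1n\Big(\sum_i\mu_i|y_i|^4\Big)^2\ge\frac1{2^{12}n}.\tag{7}$$

The tensor $T$ defines two positive semidefinite operators. The operator $Q$ acts on $L$, and the operator $\mathcal T$ acts on matrices supported on $L$:

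$$\langle z,Qz\rangle=\|T(z,\cdot,\cdot,\cdot)\|_F^2,\qquad\mathcal T(X)=\sum_i\mu_i(y_i^TXy_i)\,y_iy_i^T.$$

We have $\operatorname{tr}Q=\operatorname{tr}\mathcal T^2=e(L)$, and $\mathcal T$ vanishes on antisymmetric matrices.

**1) Controlling $\mathcal T$.** The non-commutative little Grothendieck inequality [19], [20] says the following. If $\Theta$ is a linear map from the complex $r\times r$ matrices, with the operator norm, to a Hilbert space, then there are positive semidefinite $D_1,D_2$ of trace one such that

$$\|\Theta X\|^2\le\|\Theta\|^2\big(\operatorname{tr}D_1X^*X+\operatorname{tr}D_2XX^*\big)\qquad\text{for all }X.$$

Apply it to

$$\Theta X=\big(u_i^TXu_i-r^{-1}\operatorname{tr}X\big)_i\in L^2(\mu).$$

For real symmetric $S$, the traceless part has norm at most $2\|S\|$, so (ii) gives $\|\Theta S\|^2\le4\gamma\|S\|^2$. In general $\Theta X$ depends only on $(X+X^T)/2$, whose real and imaginary parts have norm at most $\|X\|$. Hence $\|\Theta\|^2\le8\gamma$. With $D=\operatorname{Re}(D_1+D_2)/2$, every real symmetric $S$ satisfies $\|\Theta S\|^2\le16\gamma\operatorname{tr}DS^2$.

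Let $L_0$ be spanned by the eigenvectors of $D$ with eigenvalue at most $2/r$. Then $\dim L_0\ge r/2$, and

$$\|\Theta S\|^2\le\frac{32\gamma}r\|S\|_F^2\qquad\text{for symmetric }S\text{ supported on }L_0.$$

Let $L\subset L_0$ have dimension at least $r/4$. For symmetric $S$ supported on $L$,

$$\langle S,\mathcal TS\rangle=\sum_i\mu_iq_i(S)^2\le2\|\Theta S\|^2+2\Big(\frac{\operatorname{tr}S}r\Big)^2\le\frac{66}r\|S\|_F^2.$$

On the hyperplane $\operatorname{tr}S=0$ this quadratic form equals $\|\Theta S\|^2$. So the largest eigenvalue of $\mathcal T$ is at most $66/r$, and all the others are at most $32\gamma/r$. It follows that

$$\operatorname{tr}\mathcal T^4\le\frac C{r^4}+\frac{Ce(L)}{rn}\le\frac{Ce(L)}{rn}\le\frac{Ce(L)^3}{\gamma^2}.\tag{8}$$

The second inequality uses $n^2\le r^3$ and (7). The third uses (7) again.

**2) Controlling $Q$.** Start with $L=L_0$. While $\|Q\|>2^{15}e(L)^2/\gamma^2$, replace $L$ by $L'=L\cap z^\perp$, where $z$ is a unit top eigenvector of $Q$.

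In an orthonormal basis containing $z$, the entries of $T$ whose first index is $z$ have squared sum $\|Q\|$. All of them are deleted, so $e(L')\le e(L)-\|Q\|$. As long as $\dim L'\ge r/4$, we have $e(L')>0$ by (7), and hence

$$\frac1{e(L')}\ge\frac1{e(L)}+\frac{\|Q\|}{e(L)^2}>\frac1{e(L)}+\frac{2^{15}n}r.$$

After $\lfloor r/4\rfloor\ge r/8$ replacements we would have $\dim L\ge r/4$ and $1/e(L)>2^{12}n$, contradicting (7). So the procedure stops at some $L\subset L_0$ with $\dim L\ge r/4$.

Fix this $L$, and write $e=e(L)$ and $\sigma=e/\gamma$. The stopping rule and (8) give

$$\|Q\|_F^2\le\|Q\|\operatorname{tr}Q\le C\sigma^2e,\qquad\operatorname{tr}\mathcal T^4\le C\sigma^2e.\tag{9}$$

**3) The test matrix.** Define

$$M=\sum_j\mu_j\big(\langle y_j,g\rangle^2-|y_j|^2\big)y_jy_j^T.$$

The following estimate is proved in the Appendix.

**Lemma 4.** $\mathbf E\operatorname{tr}M^4\le105\max\{\|Q\|_F^2,\operatorname{tr}\mathcal T^4\}$.

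Let

$$H'=\mathbf E[P_LHP_L\mid P_Lg]=\sum_i\mu_i\zeta_iy_iy_i^T,\qquad\zeta_i=\mathbf E[\varphi(g_i)\mid P_Lg].$$

Compression and conditional expectation do not increase the expected nuclear norm, so $\mathbf E\|H\|_*\ge\mathbf E\|H'\|_*$.

Expand $\varphi=\sum_{l\ge2}a_l\mathsf h_l$ in orthonormal Hermite polynomials. Then $\zeta_i=\sum_la_l|y_i|^l\mathsf h_l(\langle y_i,g\rangle/|y_i|)$, with $\zeta_i=0$ if $y_i=0$. Hence

$$\mathbf E\zeta_i\zeta_j=\sum_{l\ge2}a_l^2\langle y_i,y_j\rangle^l\le\mathbf E\varphi(Z)^2\,\langle y_i,y_j\rangle^2.\tag{10}$$

Regressing $\langle y_j,g\rangle$ on $g_i$ also gives

$$\mathbf E\big[\varphi(g_i)(\langle y_j,g\rangle^2-|y_j|^2)\big]=\beta\langle u_i,y_j\rangle^2=\beta\langle y_i,y_j\rangle^2.$$

Since $M$ is a function of $P_Lg$, these two formulas yield

$$\mathbf E\|H'\|_F^2\le e\,\mathbf E\varphi(Z)^2,\qquad\mathbf E\langle H',M\rangle=\beta e.$$

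For $b>0$, let $M_1$ be $M$ with its eigenvalues clipped to $[-b\sigma,b\sigma]$. By Lemma 4 and (9),

$$\mathbf E\|M-M_1\|_F^2\le\frac{\mathbf E\operatorname{tr}M^4}{b^2\sigma^2}\le\frac{Ce}{b^2}.$$

Pairing $H'$ with $M_1$ and with $M-M_1$ separately, we obtain

$$|\beta|e\le b\sigma\,\mathbf E\|H'\|_*+\frac{Ce}b\sqrt{\mathbf E\varphi(Z)^2}.$$

Choose $b$, depending only on $\varphi$, so that the last term is at most $|\beta|e/2$. Then

$$\mathbf E\|H\|_*\ge\frac{|\beta|e}{2b\sigma}=\frac{|\beta|}{2b}\gamma.$$

This proves Theorem 3. ∎

## IV. Proof of Theorem 1

### A. The threshold

*Upper bound in (a).* Put $k=K(n,r)$ and $\rho=k/n$. We may assume $\rho_*<\rho<1/2$. Apply Lemma 1 with $\theta=g$. Define $t$ by $\mathbf P(|Z|>t)=\rho$, and threshold each coordinate in proportion to its weight:

$$J=\{i:|h_i|>tw_i\}=\{i:|g_i|>t\}.$$

Whatever the weights are,

$$\mathbf E|J|=k,\qquad\mathbf E\|h_J\|_1=e^{-t^2/2}\,\mathbf E\|h\|_1,\qquad(\mathbf E\|h\|_1^2)^{1/2}\le\sqrt{\pi/2}\;\mathbf E\|h\|_1.$$

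Lemma 2 gives $\operatorname{Var}(|J|/k)\le(1-\rho)/(\rho r)$. Taking expectations in (4) and using Cauchy–Schwarz,

$$2e^{-t^2/2}-1\le\sqrt{\frac{\pi(1-\rho)}{2\rho r}}\le\frac{2.25}{\sqrt r}.$$

As a function of $\rho$, the left side has derivative $\sqrt{2\pi}\,t$, so it is concave. It vanishes at $\rho_*$. At $\rho=1/2$, where $t=0.6744\ldots$, it exceeds $0.59$. Since $0.59/(1/2-\rho_*)>2.25$, it is at least $2.25(\rho-\rho_*)$ on $[\rho_*,1/2]$. Thus $\rho\le\rho_*+r^{-1/2}$.

*Lower bound in (a).* Let $G$ be an $n\times r$ standard Gaussian matrix with rows $G_i$, and let $\epsilon_i$ be independent random signs. The function $f$ is $1/t_0$-Lipschitz, so symmetrization and the contraction principle [24] give

$$\mathbf E\sup_{|\theta|=1}\frac1n\sum_if(\langle G_i,\theta\rangle)\le\psi_*+\frac2{nt_0}\mathbf E\Big|\sum_i\epsilon_iG_i\Big|<\psi_*+2\gamma.$$

Fix $G$ of rank $r$ for which the supremum is less than $\psi_*+2\gamma$. For $h=G\theta$ with $|\theta|=1$, inequality (5) with $\tau=t_0$ yields

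$$2\|h_J\|_1-\|h\|_1<2t_0\big(|J|-(\rho_*-\gamma)n\big).$$

So a matrix whose kernel is the range of $G$ satisfies (2), with unit weights, for all $k\le\rho_*n-\sqrt{rn}$.

### B. The weights are nearly constant

We turn to (b). Put $\varepsilon=\eta\gamma$, where $\eta$ is a small absolute constant, and suppose for a contradiction that $K(n,r)/n\ge\rho_*-\varepsilon/4$. The constants $c,C$ below do not depend on $\eta$.

Since $\varepsilon\ge\eta r^{-1/4}$, we can choose $r_0=r_0(\eta)\ge180$ so that $27/\sqrt r\le\varepsilon/2$ and $r\varepsilon^3\ge1$. Take $u_i,w_i$ from Lemma 1. By Lemma 3, for each Gaussian $\theta$ whose covariance has condition number at most $3$, there is $\lambda>0$ with

$$\frac1n\sum_i\mathbf Ef(\lambda w_i\langle u_i,\theta\rangle)\le\psi_*+\varepsilon.\tag{11}$$

First take $\theta\sim N(0,I)$, and rescale the weights so that the corresponding $\lambda$ equals $1$. By (6), the set $W=\{i:|w_i-1|\le1/2\}$ satisfies

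$$n-|W|\le C\varepsilon n,\qquad\sum_{i\in W}(w_i-1)^2\le C\varepsilon n.\tag{12}$$

Next take $\theta\sim N(0,I+S/2)$ with $S\in\mathcal S$, and put

$$v_i=1+\tfrac12q_i(S)\in[\tfrac12,\tfrac32].$$

By (6) and (11), the bounds (12) also hold with $\lambda w_i\sqrt{v_i}$ in place of $w_i$ and a corresponding set $W'$. We have

$$\log\lambda+\tfrac12\log v_i=\log(\lambda w_i\sqrt{v_i})-\log w_i,$$

and $|\log s|\le2|s-1|$ for $s\ge1/2$. So the squares of these numbers sum to at most $C\varepsilon n$ over $W\cap W'$. Taking differences eliminates $\lambda$ and gives

$$\sum_{i,j\in W\cap W'}(v_i-v_j)^2\le C\varepsilon n^2.$$

There are at most $C\varepsilon n^2$ other pairs, each contributing at most $1$. By (3), the $v_i$ have average $1$. Therefore

$$\frac1n\sum_iq_i(S)^2\le C\varepsilon\qquad\text{for every }S\in\mathcal S.\tag{13}$$

For small $\eta$, hypotheses (i) and (ii) of Theorem 3 now hold with $\mu_i=1/n$.

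### C. Adapting the covariance

Define

$$\Psi(a,v,s)=\mathbf Ef\Big(s\,\frac{a+\sqrt vZ}{\sqrt2}\Big),$$

and let $\nu$ be the density of $N(a/\sqrt2,v/2)$. The second derivative of $x\mapsto f(sx)$ is the measure $(2s/t_0)(\delta_{t_0/s}+\delta_{-t_0/s}-\delta_0)$. The heat equation and direct differentiation give

$$\partial_v\Psi=\frac s{2t_0}\big[\nu(t_0/s)+\nu(-t_0/s)-\nu(0)\big],\qquad\partial_s^2\Psi=\frac{2t_0}{s^3}\big[\nu(t_0/s)+\nu(-t_0/s)\big].$$

In particular, $\Psi$ is convex in $s>0$. For $v\in[1/2,3/2]$ and $s\in[1/4,9/4]$, the following bounds hold uniformly.

- The derivatives $\partial_v\Psi$, $\partial_v^2\Psi$ and $\partial_s\partial_v\Psi$ are bounded for all real $a$.
- $|\Psi|+|\partial_s\Psi|\le C(1+|a|)$.
- $\partial_s^2\Psi\ge c$ when $|a|\le2$.

Let $\varphi(a)=\partial_v\Psi(a,1,1)$, which is bounded and even. For $b>0$,

$$\mathbf E\Psi(\sqrt bZ,v,s)=\psi\big(s\sqrt{(b+v)/2}\big).\tag{14}$$

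Differentiate (14) in $v$, and then in $b$, at $b=v=s=1$. This gives

$$\mathbf E\varphi(Z)=\tfrac14\psi'(1)=0,\qquad\mathbf E[\varphi(Z)(Z^2-1)]=\tfrac18\psi''(1)>0.$$

Hence Theorem 3 gives $\mathbf E\|H(g)\|_*\ge c_0\gamma$, with $c_0$ absolute.

Put

$$A_0(g)=\frac1n\sum_{i\in W}\Psi(g_i,1,w_i),\qquad A_1(g)=\frac1n\sum_{i\in W}w_i\,\partial_s\Psi(g_i,1,w_i).$$

By (12) and (14),

$$\mathbf EA_0\ge\psi_*-C\varepsilon,\qquad|\mathbf EA_1|=\Big|\frac1n\sum_{i\in W}w_i\psi'(w_i)\Big|\le C\sqrt\varepsilon.$$

Also $\operatorname{tr}H=\frac1n\sum_i\varphi(g_i)$ has mean zero.

Call $g$ *typical* if $|g|^2\le2r$ and each of $A_0$, $A_1$ and $\operatorname{tr}H$ is within $\varepsilon$ of its mean. By Lemma 2 and Chebyshev's inequality, $g$ fails to be typical with probability at most $C/(r\varepsilon^2)\le C\varepsilon$. Since $\|H\|_*\le\sup|\varphi|$ always, some typical $g$ has $\|H(g)\|_*\ge c_0\gamma-C\varepsilon$. Fix this $g$. By (1), there is $S\in\mathcal S$ with

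$$\langle H(g),S\rangle\ge\tfrac12c_0\gamma-C\varepsilon.\tag{15}$$

Use the test vector $\theta\sim N\big(g/\sqrt2,\ \tfrac12(I+S/2)\big)$, and again put $v_i=1+q_i(S)/2$. Since $f\ge0$, we may discard the indices outside $W$ in (11). So the convex function

$$\Phi(\lambda)=\frac1n\sum_{i\in W}\Psi(g_i,v_i,\lambda w_i)$$

satisfies

$$\inf_{\lambda>0}\Phi(\lambda)\le\psi_*+\varepsilon.\tag{16}$$

We now bound $\Phi$ from below. For $i\in W$, Taylor's theorem gives

$$\Psi(g_i,v_i,w_i)=\Psi(g_i,1,w_i)+\varphi(g_i)(v_i-1)+O\big((v_i-1)^2+(w_i-1)^2\big).$$

Sum over $W$. Restoring the indices outside $W$ in the middle term costs $O(\varepsilon)$. By (12), (13) and (15),

$$\Phi(1)=A_0(g)+\tfrac12\langle H(g),S\rangle+O(\varepsilon)\ge\psi_*+\tfrac14c_0\gamma-C\varepsilon.$$

The bound on $\partial_s\partial_v\Psi$ and (13) give

$$|\Phi'(1)|\le|A_1(g)|+\frac Cn\sum_i|v_i-1|\le C\sqrt\varepsilon.$$

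Finally, $\frac1n\sum_ig_i^2=|g|^2/r\le2$. For small $\eta$, at least $n/4$ indices in $W$ therefore have $|g_i|\le2$. Hence $\Phi''\ge c_1$ on $[1/2,3/2]$, with $c_1>0$ absolute.

For small $\eta$ we have $|\Phi'(1)|<c_1/2$. Then $\Phi$ attains its minimum in $[1/2,3/2]$, and

$$\inf\Phi\ge\Phi(1)-\frac{\Phi'(1)^2}{2c_1}\ge\psi_*+\tfrac14c_0\gamma-C\varepsilon.$$

Together with (16), this gives $c_0\gamma\le C\varepsilon=C\eta\gamma$, which is false for small $\eta$. So (b) holds with $c=\eta/4$. ∎

## V. Euclidean Sections

We prove Theorem 2. In this section constants may depend on $p$.

Since $\varepsilon^2n\ge n^{2/3}$, we may assume that $r\ge\max(4,n^{2/3})$. Then $\varepsilon\ge r^{-1/4}$. It suffices to derive a contradiction from $\varepsilon\le\eta\gamma$, for a small constant $\eta=\eta(p)$.

Write the rows of $X$ as $w_iu_i^T$, with $w_i\ge0$ and $|u_i|=1$. Put $\mu_i=w_i^p/\sum_jw_j^p$. For some $b>0$, the hypothesis becomes

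$$\sum_i\mu_i|\langle u_i,\theta\rangle|^p=b\,(|\theta|^2/r)^{p/2}\,(1+O(\varepsilon))\qquad\text{for all }\theta.\tag{17}$$

Let $\Psi_p(a,v)=\mathbf E|a+\sqrt vZ|^p$. The second derivative of $|t|^p$ is a measure whose mass on unit intervals is uniformly bounded. By the heat equation, $\partial_v\Psi_p$ and $\partial_v^2\Psi_p$ are therefore bounded for $a\in\mathbb R$ and $v\in[1/2,3/2]$.

Fix $x$ with $|x|^2\le2r$, fix $S\in\mathcal S$, and take $\theta\sim N(x,I+S/2)$. Then $|\theta|^2/r$ has mean $1+|x|^2/r\in[1,3]$ and variance $O(1/r)$. For $y\ge0$ and $y_0\ge1$ we have $|y^{p/2}-y_0^{p/2}|\le|y-y_0|$. Taking expectations in (17) thus gives

$$\sum_i\mu_i\Psi_p\big(\langle u_i,x\rangle,1+\tfrac12q_i(S)\big)=b\big[(1+|x|^2/r)^{p/2}+O(\varepsilon)\big].$$

The case $x=0$, $S=0$ shows that $b=O(1)$. The main term on the right does not depend on $S$, so

$$\sum_i\mu_i\Big[\Psi_p\big(\langle u_i,x\rangle,1+\tfrac12q_i(S)\big)-\Psi_p\big(\langle u_i,x\rangle,1\big)\Big]=O(\varepsilon).\tag{18}$$

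First take $x=0$. Applying (18) to $S$ and to $-S$ gives

$$\sum_i\mu_i\big(1\pm\tfrac12q_i(S)\big)^{p/2}=1+O(\varepsilon).$$

Because $p<2$, we have $(1+q/2)^{p/2}+(1-q/2)^{p/2}\le2-cq^2$ for $|q|\le1$. Adding the two relations proves the first estimate below. A Taylor expansion of either relation then proves the second:

$$\sum_i\mu_iq_i(S)^2=O(\varepsilon),\qquad\sum_i\mu_iq_i(S)=O(\varepsilon).\tag{19}$$

Let $B=\sum_i\mu_iu_iu_i^T$. The matrix $B-I/r$ is traceless, so (1) and (19) give $\|B-I/r\|_*=O(\varepsilon)$. In particular $\|B\|_F\le r^{-1/2}+O(\varepsilon)=O(\varepsilon)$. For small $\eta$, hypotheses (i) and (ii) of Theorem 3 hold.

Define the bounded, even, centered function

$$\varphi(a)=\partial_v\Psi_p(a,1)-\mathbf E\,\partial_v\Psi_p(Z,1).$$

Differentiating $\mathbf E\Psi_p(\sqrt sZ,v)=(s+v)^{p/2}\,\mathbf E|Z|^p$ in $v$ and in $s$ shows that

$$\mathbf E[\varphi(Z)(Z^2-1)]=p\Big(\frac p2-1\Big)2^{p/2-2}\,\mathbf E|Z|^p\ne0.$$

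Hence Theorem 3 gives $\mathbf E\|H(g)\|_*\ge c\gamma$.

On the other hand, suppose $|g|^2\le2r$ and take $x=g$ in (18). Taylor's theorem and (19) give $\langle H(g),S\rangle=O(\varepsilon)$ for every $S\in\mathcal S$. By (1),

$$\|H(g)\|_*\le C\varepsilon+|\operatorname{tr}H(g)|.$$

Formula (10) with $L=\mathbb R^r$ gives $\mathbf E(\operatorname{tr}H)^2\le C\|B\|_F^2=O(\varepsilon^2)$. The event $|g|^2>2r$ has probability at most $2/r$, and $\|H\|_*$ is bounded. Therefore

$$c\gamma\le\mathbf E\|H(g)\|_*\le C\varepsilon\le C\eta\gamma,$$

which is false for small $\eta$. So $\varepsilon>\eta\sqrt{r/n}$, and Theorem 2 follows. ∎

## VI. Conclusion

Every measurement matrix reduces to a weighted tight frame, whose weights can be analyzed one at a time. This shows that no design exceeds the threshold $\rho_*=0.2390\ldots$ as the dimension of the kernel grows. Adapting the covariance of the test vector shows that the loss of order $\sqrt{r/n}$ in Gaussian constructions is unavoidable, both for $\ell_1$ decoding and for Euclidean sections of $\ell_p^n$.

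We have not determined the best constants in front of $\sqrt{r/n}$, nor the asymptotic value of $K(n,r)/n$ for a fixed $r\ge3$. The conditions $r\ge n^{2/3}$ and $\varepsilon\ge n^{-1/6}$ cover every fixed rate and every fixed distortion as $n\to\infty$, but we do not claim that these exponents are optimal.

## Appendix: Proofs of Lemmas 2 and 4

### A. Proof of Lemma 2

Let $\Sigma$ be the covariance of $\theta$, and let $\Gamma$ be the correlation matrix of the variables $\langle u_i,\theta\rangle$. By (3), their covariance matrix has norm at most $\lambda_{\max}(\Sigma)n/r$. Each of their variances is at least $\lambda_{\min}(\Sigma)$. Thus $\|\Gamma\|\le\kappa n/r$.

Entrywise multiplication by a correlation matrix does not increase the operator norm, so $\|\Gamma^{\circ l}\|\le\kappa n/r$ for every $l\ge1$. Expand $Y_i$ in orthonormal Hermite polynomials of the standardized variable $\langle u_i,\theta\rangle$. Let $a^{(l)}\in\mathbb R^n$ collect the coefficients of degree $l$. Then

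$$\operatorname{Var}\sum_iY_i=\sum_{l\ge1}\langle a^{(l)},\Gamma^{\circ l}a^{(l)}\rangle\le\frac{\kappa n}r\sum_{l\ge1}|a^{(l)}|^2=\frac{\kappa n}r\sum_i\operatorname{Var}Y_i.$$

Dividing by $n^2$ proves the lemma. ∎

### B. Proof of Lemma 4

Let $\xi$ be the coordinate vector of $P_Lg$ in an orthonormal basis of $L$. Then

$$M_{ab}=\sum_{c,d}T_{abcd}(\xi_c\xi_d-\delta_{cd}).$$

Wick's formula writes $\mathbf E\operatorname{tr}M^4$ as a sum over pairings of eight Gaussian factors. There are at most $105$ pairings, and the centering excludes pairs within one copy of $M$.

Each term is a complete contraction of four copies of the symmetric tensor $T$. Its pattern is a loopless $4$-regular multigraph, which contains the cycle $1,2,3,4$ because of the trace. Suppose copies $1$ and $2$ share $j$ edges. The cycle forces $1\le j\le3$. There are $8-2j$ edges between $\{1,2\}$ and $\{3,4\}$, so copies $3$ and $4$ also share $j$ edges.

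By Cauchy–Schwarz, the term is at most $\|T\otimes_jT\|_F^2$ in absolute value, where $\otimes_j$ contracts $j$ pairs of indices. For $j=2$ this equals $\operatorname{tr}\mathcal T^4$. For $j=1,3$, let $F$ be $T$ written as a matrix with one row index and three column indices. The two contractions are $F^TF$ and $FF^T=Q$, and both have Frobenius norm $\|Q\|_F$. ∎
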